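\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{examples}[equation]{Examples}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{idea}[equation]{Idea of proof}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\BC}{\mathcal{B}}
\newcommand{\IC}{\mathcal{I}}
\newcommand{\ZC}{\mathcal{Z}}
\newcommand{\e}{\varepsilon}
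\newcommand{\cut}[1]{\|#1\|_{\mathrm{cut}}}
\newcommand{\inv}[1]{\|#1\|_{\mathrm{inv}}}
\newcommand{\bx}[1]{\|#1\|_{\square}}

\title{Higher-order mixing and cohomology in probability groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gowers showed that a finite group mixes the triples $(g,h,gh)$ exactly when it has no nontrivial representations of small dimension. We find the corresponding criterion at every higher order, the next pattern being $(g,h)$, $(gh,l)$, $(g,hl)$, $(h,l)$. A probability group is \emph{mixing of order $k$} if and only if it is mixing and its cohomology with circle coefficients vanishes in degrees $2,\dots,k$. This follows from a Fourier-type decomposition in which cohomology classes take the place of characters. As a consequence, we obtain inverse theorems with polynomial correlation bounds for the box norm along $k+1$ dependent directions, for every $k$ and all sufficiently quasirandom finite groups. For $k=2$, a function of large norm correlates with a $2$-cocycle times $u(g)v(h)w(gh)$. For every $k$, it correlates with a product of lower-order functions on a finite cover of the group. Large alternating groups mix to order exactly one, large special unitary groups to order exactly two, and universal Frattini covers of quasirandom groups to all orders.
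\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\noindent\textit{Note to the reader.} The main result is Theorem \ref{thm:main}. Its consequences for finite and compact groups are Theorems \ref{thm:compact} and \ref{thm:cover}. To read these two, one needs only the norms of Subsections \ref{ss:norms} and \ref{ss:invnorm} and the definition of cohomology in Subsection \ref{ss:cohom}.

\section{Overview of probability groups and box norms}

We first recall the setting and the two classical norms that we will study in it.

\subsection{Probability groups}

Following Tserunyan \cite{Ts}, a \emph{probability group} is a group $G$ with a countably additive probability measure on a $\sigma$-algebra on $G^n$, for each $n\ge1$, such that:
\begin{itemize}
\item coordinate permutations and projections preserve the measures;
\item maps given by group words are measurable;
\item Fubini's theorem holds;
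\item the measure on $G$ is invariant under inversion and under translations on both sides.
\end{itemize}
The $\sigma$-algebra on $G^n$ may be larger than the product $\sigma$-algebra. Compact groups (always metrizable below) are probability groups, and so are their ultraproducts with the Loeb measures \cite[Section 2]{Ts}. Inclusions between $\sigma$-algebras are meant modulo null sets.

Let $V$ be a finite set. For $y\in G^V$ and $S\subseteq V$, write $y_S$ for the restriction of $y$ to $S$. We abbreviate $S\setminus\{j\}$ and $S\cup\{j\}$ to $S-j$ and $S+j$, and call the sets $S-j$ the \emph{faces} of $S$. Let $\BC_S$ be the $\sigma$-algebra of measurable subsets of $G^V$ that depend only on $y_S$, and put $\BC_{<S}:=\bigvee_{j\in S}\BC_{S-j}$. The following is familiar from hypergraph limit theory \cite{ES}.

\begin{lemma}[Independence]\label{lem:indep}
If $f\in L^\infty(\BC_S)$, then $\E\big(f\mid\bigvee_{R\not\supseteq S}\BC_R\big)=\E(f\mid\BC_{<S})$.
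\end{lemma}
\begin{proof}
We may assume that the right side is $0$. A product of bounded $\BC_R$-measurable functions, $R\not\supseteq S$, becomes $\BC_{<S}$-measurable once the coordinates outside $S$ are fixed. By Fubini, it is orthogonal to $f$.
\end{proof}

\subsection{Cut and box norms}\label{ss:norms}

Let $|S|=k+1\ge2$. For a bounded measurable function $f$ on $G^S$, put
\begin{align*}
\cut f&:=\sup_{|u_j|\le1}\Big|\int f(y)\prod_{j\in S}u_j(y_{S-j})\,dy\Big|,\\
\bx f^{2^{k+1}}&:=\int\prod_{\omega\in\{0,1\}^S}\mathsf C^{|\omega|}f(y^\omega)\,dy^0\,dy^1,
\end{align*}
where $y^\omega:=(y_j^{\omega_j})_{j\in S}$ and $\mathsf C$ is complex conjugation. Thus $\cut f=0$ exactly when $\E(f\mid\BC_{<S})=0$. For $|f|\le1$, we have the standard inequalities
\begin{equation}\label{eq:norms}
\bx f^{2^{k+1}}\le\cut f\le\bx f
\qquad\text{and}\qquad
\bx f^{2^k}\le\|f\|_{L^2}^2 .
\end{equation}
The first comes from fixing $y^1$, and the second from Cauchy--Schwarz \cite{G1}. For the third, each variable occurs in $2^k$ factors, so H\"older's inequality in one variable at a time gives $\bx f\le\|f\|_{L^{2^k}}$.

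\section{Invariant functions and their cohomology}

Throughout this section, $G$ is an arbitrary probability group.

\subsection{Invariant functions}

Call $f$ on $G^S$ \emph{invariant} if $f(gy)=f(y)$ for all $g$ and $y$, where $g$ multiplies every coordinate on the left. For $S=[0,k]:=\{0,\dots,k\}$, an invariant function is the same as an arbitrary function of the $k$ variables $g_i:=y_{i-1}^{-1}y_i$. We use both descriptions.

In the variables $g_i$, the box norm differentiates along $k+1$ directions in $G^k$, which are therefore dependent. For abelian $G$ and $k=2$, these directions are $(1,0)$, $(0,1)$ and $(1,-1)$.

Let $\IC_S\subseteq\BC_S$ consist of the invariant sets, and put $\IC_{<S}:=\bigvee_{j\in S}\IC_{S-j}$. Let $\ZC_S$ consist of the sets in $\IC_S$ that agree a.e.\ with a set in $\BC_{<S}$. Then
\[
\IC_{<S}\subseteq\ZC_S\subseteq\IC_S,
\]
and our problem is to measure the gap in the first inclusion. For bounded invariant $f$ on $G^S$, we have
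\begin{equation}\label{eq:projZ}
\E(f\mid\BC_{<S})=\E(f\mid\ZC_S).
\end{equation}
Indeed, the left side is a.e.\ fixed by each translation, so it agrees a.e.\ with the average of its translates, which is invariant.

\begin{lemma}[Free faces]\label{lem:free}
Let $T$ be a face of $S\subseteq V$, and let $f\in L^\infty(\IC_S)$. Then
\[
\E\Big(f\ \Big|\ \IC_T\vee\bigvee_{R\not\supseteq T}\IC_R\Big)=\E(f\mid\IC_{<S}).
\]
\end{lemma}
\begin{proof}
The $\sigma$-algebra on the left contains $\IC_{<S}$, so we may assume that $\E(f\mid\IC_{<S})=0$. Write $S=T+s$ and pass to the coordinates $x_v:=y_s^{-1}y_v$, $v\ne s$. In these coordinates, $\IC_S$ becomes $\BC_T$, each $\IC_{S-t}$ with $t\in T$ becomes $\BC_{T-t}$, and each $\IC_R$ is contained in $\BC_{R-s}$. For $u\in L^\infty(\IC_T)$, the function $fu$ is thus $\BC_T$-measurable and orthogonal to $L^2(\BC_{<T})$. Apply Lemma \ref{lem:indep} to it.
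\end{proof}

\begin{lemma}[Filling in a face]\label{lem:fill}
If $|W|=k+2$ and $i\in W$, then $\ZC_{W-i}\subseteq\bigvee_{j\ne i}\ZC_{W-j}$.
\end{lemma}
\begin{proof}
Let $h\in L^\infty(\ZC_{W-i})$ and $h':=\E(h\mid\bigvee_{j\ne i}\ZC_{W-j})$. Since $h(y_{W-i})=h(y_i^{-1}y_{W-i})$, and $h$ agrees a.e.\ with a $\BC_{<W-i}$-measurable function, $h$ is measurable with respect to $\bigvee_{j\ne i}\IC_{W-j}$. So it suffices to show that $\int(h-h')\prod_{j\ne i}u_j=0$ for $u_j\in L^\infty(\IC_{W-j})$.

Now $h-h'$ is measurable with respect to $\bigvee_{|T|\le k}\BC_T$. By Lemma \ref{lem:indep} and \eqref{eq:projZ}, we may therefore replace each $u_j$ by $\E(u_j\mid\ZC_{W-j})$. The integral then vanishes by the definition of $h'$.
\end{proof}

\subsection{Cohomology}\label{ss:cohom}

Let $\T$ be the unit circle. A \emph{$k$-cochain} is an invariant measurable function $c:G^{k+1}\to\T$, taken up to a.e.\ equality. With $W:=[0,k+1]$, its \emph{coboundary} is
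\[
\delta c(y):=\prod_{i\in W}c(y_{W-i})^{(-1)^i}.
\]
We call $c$ a \emph{cocycle} if $\delta c=1$, and write $H^k(G)$ for the group of $k$-cocycles modulo coboundaries. For finite $G$, this is the ordinary group $H^k(G,\T)$; in particular, $H^2(G)$ is the Schur multiplier. For compact $G$, it is Moore's measurable cohomology \cite{AM}.

Fixing a typical $y_0$ in the identity $\delta c=1$ writes a cocycle as a product of $\T$-valued functions of the faces. These functions need not be invariant. Hence every cocycle is $\ZC_{[0,k]}$-measurable.

Our constructions will produce a different function on each face of $W$, and the next lemma converts such families into cocycles. For the analogous use of cohomology in compact abelian groups, see Austin \cite{Au}.

\begin{lemma}\label{lem:partite}
Let $k\ge1$, $S:=[0,k]$ and $W:=[0,k+1]$. Call $\prod_{j\in S}v_j(y_{S-j})$ an \emph{invariant product} if the $v_j$ are invariant and $\T$-valued.
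\begin{enumerate}[\upshape(a)]
\item If $F_{W-i}$, $i\in W$, are invariant $\T$-valued functions with $\prod_iF_{W-i}(y_{W-i})^{(-1)^i}=1$ a.e., then $F_S$ is a cocycle times an invariant product.
\item A $k$-cocycle that is an invariant product is a coboundary.
\end{enumerate}
\end{lemma}
\begin{proof}
We write $\T$ additively. Put $n:=k+1$ in (a) and $n:=k$ in (b). For $p,q\ge-1$, let $D^{p,q}$ consist of the families $(f_R)$, indexed by $R\subseteq[0,n]$ with $|R|=p+1$, where $f_R(y_R;z_0,\dots,z_q)$ is a $\T$-valued function, invariant in all its variables together. Taking alternating sums over the faces of $R$, and over omitted $z$'s, gives commuting differentials $\partial:D^{p,q}\to D^{p+1,q}$ and $\delta:D^{p,q}\to D^{p,q+1}$.

\emph{For $p\ge0$, the complex $0\to D^{p,-1}\to D^{p,0}\to\cdots$ is exact.} Normalizing one of the $y$'s to be $1$ removes the invariance requirement. After this, fixing a typical value of $z_0$ in $\delta f=0$ exhibits $f$ as a coboundary.

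\emph{For $q\ge0$, the complex $0\to D^{-1,q}\to D^{0,q}\to\cdots$ is exact at $D^{p,q}$ for $p<n$.} Normalize $z_0=1$, regard the other $z$'s as parameters, and induct on $p$. The case $p=-1$ is clear. Let $p\ge0$ and $\partial f=0$. For a typical $w\in G$, put $b_R:=f_{R+0}(w,y_R)$ if $0\notin R$, and $b_R:=0$ otherwise. Subtracting $\partial b$, we may assume that $f_R=0$ whenever $0\notin R$. Then $(f_{R+0})_R$ is a cocycle of degree $p-1$ on $[1,n]$, with $y_0$ as a further parameter, and the inductive hypothesis applies.

Call $(f^p)_{p=-1}^k$ a \emph{staircase} if $f^p\in D^{p,k-1-p}$ and $\partial f^{p-1}=(-1)^p\delta f^p$ for $0\le p\le k$. A cocycle $c$ gives the staircase $f^p_R:=c(y_R,z_0,\dots,z_{k-1-p})$, both ends of which are $c$.

(a) By $\partial$-exactness, $f^k:=(F_{W-i})_i$ extends downward to a staircase, and $c:=f^{-1}$ is a cocycle. Subtract the staircase of $c$, so that $f^{-1}=0$. Now $\delta$-exactness gives $f^p\in\operatorname{im}\partial+\operatorname{im}\delta$ successively for $p=0,\dots,k$: if $f^{p-1}=\delta h+\partial h'$, then $\delta(f^p-(-1)^p\partial h)=0$. For $p=k$ there is no $\delta$-term, so $f^k\in\operatorname{im}\partial$, as required.

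(b) The staircase of $c$ has $f^k\in\operatorname{im}\partial$. The same induction, run downward using $\partial$-exactness, gives $c=f^{-1}\in\operatorname{im}\delta$.
\end{proof}

\section{Mixing of higher order}

\subsection{The invariant norm}\label{ss:invnorm}

For bounded invariant functions $f_0,\dots,f_{k+1}$ on $G^{k+1}$ and $W:=[0,k+1]$, put
\[
\Lambda(f_0,\dots,f_{k+1}):=\int\prod_{i\in W}f_i(y_{W-i})\,dy .
\]
For $k=1$ and $k=2$, these forms are
\[
\int f_0(h)f_1(gh)f_2(g)
\qquad\text{and}\qquad
\int f_0(h,l)f_1(gh,l)f_2(g,hl)f_3(g,h).
\]
The cut norm is exactly the norm that governs them: $\cut{f_0}$ is the supremum of $|\Lambda|$ over invariant $f_1,\dots,f_{k+1}$ bounded by $1$. To see this, fix $y_0$ for one inequality, and take $f_j:=u_j(y_0^{-1}\,\cdot)$ for the other.

For invariant $f$, define $\inv f$ in the same way as $\cut f$, but allowing only \emph{invariant} test functions $u_j$. For $k=1$ this is $|\int f|$. For $k=2$ it is the largest correlation of $f(g,h)$ with a product $u(g)v(h)w(gh)$.

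Gowers's theorem \cite{G2} says that the two norms nearly agree when $k=1$ and the group is quasirandom. Here a compact group is \emph{$D$-quasirandom} if it has no nontrivial unitary representation of dimension less than $D$. In such a group,
\begin{equation}\label{eq:gowers}
\cut f\le\inv f+D^{-1/2}\qquad(k=1,\ |f|\le1);
\end{equation}
see also \cite[Proposition 3]{BT} and \cite[Section 5]{Ts}. For the patterns $(g,x,gx,xg)$ and $(x,xg,xg^2)$, quasirandomness is again sufficient \cite{BT,Ts,Ta,BHR}. For the form $\Lambda$ with $k=2$, it is not.

\begin{example}\label{ex:spin}
Let $\tilde G\to G$ be a central extension of a finite group by $\{\pm1\}$, with $\tilde G$ being $D$-quasirandom; for instance, $\mathrm{SL}_2(q)\to\mathrm{PSL}_2(q)$ with $q$ odd and large. Choose a section $s$ and put $c(g,h):=s(g)s(h)s(gh)^{-1}$. Associativity gives $\Lambda(c,c,c,c)=1$, so $\cut c=1$. However, the correlation of $c$ with $u(g)v(h)w(gh)$ equals the average over $\tilde G^2$ of $\tilde u(g)\tilde v(h)\tilde w(gh)$, where the tildes denote odd extensions. These have mean $0$, so $\inv c\le D^{-1/2}$.
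\end{example}

\begin{defn}
A probability group is \emph{mixing of order $k$} if $\ZC_S=\IC_{<S}$ whenever $2\le|S|\le k+1$.
\end{defn}

Order $0$ is no condition. Order $1$ says that $\int u(x)v(xg)\,dx=\int u\int v$ for a.e.\ $g$, which is equivalent to mixing in the sense of \cite[Section 3]{Ts}. We show below that, in general, the definition amounts to equality of the two norms.

\subsection{Independent coordinates}

The use of mixing is that it provides independent coordinates for the invariant functions of low order, as in the Aldous--Hoover theorem \cite{Ka}.

Let $V$ be a finite linearly ordered set, whose subsets are always listed in increasing order. In this subsection, $T$ ranges over the subsets of $V$ with $2\le|T|\le k$. Enlarge the probability space $G^V$ by independent uniform variables $\rho_T\in[0,1]$. For a family $(\eta_T)$, write $\eta|_U:=(\eta_T)_{T\subseteq U}$.

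\begin{lemma}[Coordinates]\label{lem:coord}
Let $G$ be mixing of order $k-1$, and let countably many $\IC_{<[0,k]}$-measurable functions be given. There are independent uniform variables $\eta_T\in[0,1]$ such that:
\begin{enumerate}[\upshape(a)]
\item for fixed $\rho$, each $\eta_T$ is an invariant function of $y_T$;
\item for each $S\subseteq V$ of size $k+1$, the given functions evaluated at $y_S$ are a.s.\ Borel functions of $\eta|_S$.
\end{enumerate}
\end{lemma}
\begin{proof}
A countably generated $\sigma$-algebra is generated by one $[0,1]$-valued function. We choose invariant functions $\xi_m:G^m\to[0,1]$ for $m=k,k-1,\dots,2$, and write $\xi_T:=\xi_{|T|}(y_T)$. Choose $\xi_k$ so that the given functions are functions of its values on the faces. Then choose $\xi_{m-1}$ so that, for $|T|=m$, the conditional law of $\xi_T$ given $\IC_{<T}$ is a function of $(\xi_R)_{R\subsetneq T}$.

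By Lemma \ref{lem:indep}, \eqref{eq:projZ} and mixing, this is also the conditional law of $\xi_T$ given $\bigvee_{R\not\supseteq T}\BC_R$. Let $P$ be its distribution function, and put
\[
\eta_T:=(1-\rho_T)P(\xi_T-)+\rho_TP(\xi_T).
\]
Then $\eta_T$ is uniform and independent of $(\eta_R)_{R\not\supseteq T}$. Ordering the sets $T$ by size shows that all the $\eta_T$ are independent. Finally, $\xi_T$ is a.s.\ the $\eta_T$-quantile of $P$, so by induction it is a Borel function of $\eta|_T$.
\end{proof}

\begin{lemma}[Freezing a vertex]\label{lem:freeze}
Let $G$ be mixing of order $k-1$, let $|S|=k+1$ and $W=S+z$ with $z\notin S$, and let $h_j\in L^\infty(\IC_{<W-j})$ for $j\in W$. There are invariant functions $v_j^\sigma$ on $G^{S-j}$, $j\in S$, depending measurably on a random parameter $\sigma$ independent of $y$, such that
\[
\big(h_z,(h_j)_{j\in S}\big)\quad\text{and}\quad\big(h_z,(v_j^\sigma)_{j\in S}\big)
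\]
have the same joint law.
\end{lemma}
\begin{proof}
Write each $h_j$ as a function of $\eta|_{W-j}$. Replace the $\eta_T$ with $z\in T$ by fresh independent uniform variables, and let $\sigma$ consist of these and $\rho$.
\end{proof}

\begin{prop}\label{prop:norms}
If $G$ is mixing of order $k-1$, then every bounded invariant $f$ on $G^S$, $|S|=k+1$, satisfies
\[
\inv f=\cut{\E(f\mid\IC_{<S})}.
\]
Consequently, $G$ is mixing of order $k$ if and only if $\cut f=\inv f$ for all bounded invariant $f$ on $G^2,\dots,G^{k+1}$.
\end{prop}
\begin{proof}
Put $f':=\E(f\mid\IC_{<S})$. Clearly $\inv f=\inv{f'}\le\cut{f'}$. Conversely, for arbitrary test functions $u_j$, and with $W:=S+z$ for a new vertex $z$,
\[
\int f'\prod_{j\in S}u_j(y_{S-j})=\int f'\prod_{j\in S}u_j(y_z^{-1}y_{S-j}).
\]
The $j$th factor on the right is $\IC_{W-j}$-measurable. By Lemma \ref{lem:free} with $T=S-j$, it may be replaced by its conditional expectation on $\IC_{<W-j}$. Lemma \ref{lem:freeze} then writes the integral as an average of correlations of $f'$ with invariant test functions. Hence $\cut{f'}\le\inv{f'}$.

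If $\ZC_S=\IC_{<S}$, then $\cut{f-f'}=0$, so $\cut f=\inv f$. Conversely, if the norms agree and $f\in L^\infty(\ZC_S)$, then $\cut{f-f'}=\inv{f-f'}=0$, so $f=f'$. Induction on $k$ finishes the proof.
\end{proof}

\section{The cohomological decomposition}

\subsection{Cocycles are the only obstructions}

We can now state our main result.

\begin{theorem}\label{thm:main}
Let $k\ge2$ and $S:=[0,k]$. If a probability group $G$ is mixing of order $k-1$, then there is an orthogonal decomposition
\[
L^2(\ZC_S)=\bigoplus_{[c]\in H^k(G)}c\cdot L^2(\IC_{<S}).
\]
\end{theorem}

Coboundaries are $\IC_{<S}$-measurable, so each summand depends only on the class $[c]$. Induction on $k$ gives at once:

\begin{cor}\label{cor:criterion}
A probability group is mixing of order $k$ if and only if it is mixing and $H^j(G)=0$ for $2\le j\le k$.
\end{cor}

Write $f_c:=\E(f\bar c\mid\IC_{<S})$ for the ``Fourier coefficient'' of $f$ at the cocycle $c$. The next corollary is the counterpart of the Fourier expansions of a convolution and of the $U^2$ norm.

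\begin{cor}\label{cor:inverse}
In the setting of Theorem \ref{thm:main}, let $f,f_0,\dots,f_{k+1}$ be invariant and bounded by $1$. Then
\[
\Lambda(f_0,\dots,f_{k+1})=\sum_{[c]}\Lambda\big((f_0)_c,(f_1)_{\bar c},(f_2)_c,\dots\big),
\qquad
\bx f^{2^{k+1}}=\sum_{[c]}\bx{f_c}^{2^{k+1}},
\]
and $\sup_c\inv{f\bar c}\ge\bx f^{2^{k+2}}$.
\end{cor}
\begin{proof}
We start with the box norm. By Lemma \ref{lem:indep}, the factor with $\omega=0$ may be replaced by $\E(f\mid\ZC_S)=\sum_{[c]}cf_c$. As $c$ is a product of $\T$-valued functions of the faces, $\prod_\omega\mathsf C^{|\omega|}c(y^\omega)=1$. So the term indexed by $[c]$ is
\[
\int f_c(y^0)\prod_{\omega\ne0}\mathsf C^{|\omega|}(f\bar c)(y^\omega).
\]
We replace $f\bar c$ by $f_c$ in the remaining factors, in order of increasing $|\omega|$. To justify this, choose $j$ with $\omega_j=1$. The face of $y^\omega$ omitting $j$ occurs in exactly one other factor, which has already been replaced, so Lemma \ref{lem:free} applies.

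The formula for $\Lambda$ is proved in the same way: expand $f_0$, use $\delta c=1$, and apply Lemma \ref{lem:free} to the faces $W\setminus\{0,i\}$, where $W=[0,k+1]$.

Finally, $\sum_{[c]}\bx{f_c}^{2^k}\le\sum_{[c]}\|f_c\|_{L^2}^2\le1$ by \eqref{eq:norms}, so $\sup_c\bx{f_c}\ge\bx f^2$. By Proposition \ref{prop:norms} and \eqref{eq:norms}, $\inv{f\bar c}=\cut{f_c}\ge\bx{f_c}^{2^{k+1}}$.
\end{proof}

\begin{idea}
Condition on all the invariant information carried by sets of at most $k$ points. On $k+2$ points, any $k+1$ faces become independent, and they determine the last face. On $k+3$ points, these relations are rigid enough to make each face a compact abelian group, with the relations given by addition. The groups vary with the conditioning, so their characters are not yet functions on $G^{k+1}$. Here mixing enters: the conditioning consists of independent coordinates, so we can freeze those that involve a reference simplex. Transporting a character from that simplex to all others then produces a cocycle.
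\end{idea}

\begin{remark}
The appearance of an abelian group at the top of such a structure goes back to Host and Kra \cite{HK}. Ziegler \cite[Theorem A]{Z1} proves an abelian extension theorem for box factors of actions of abelian groups. Goodrick, Kim and Kolesnikov \cite{GKK} find abelian groups in the first failure of higher uniqueness in stable theories. Lemma \ref{lem:K5} below is a measure-theoretic statement of this kind; its first half follows the classical derivation of a group from generalized associativity, for which see \cite{Ma}. The further step needed here is to turn the characters of these groups into cocycles of $G$ itself.
\end{remark}

\subsection{Proof of Theorem \ref{thm:main}}

We begin with a lemma about random variables on the edges of a complete graph.

\begin{lemma}\label{lem:K5}
Let $N$ be a finite set with $|N|\ge5$. Let $\zeta_{ab}=\zeta_{ba}\in[0,1]$, for distinct $a,b\in N$, be random variables such that:
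\begin{enumerate}[\upshape(i)]
\item each $\zeta_{ab}$ is a.s.\ a function of $(\zeta_{ac})_{c\ne a,b}$;
\item for distinct $a,b,c$, the variable $\zeta_{ab}$ is independent of the family of all $\zeta_e$ with $e\not\subseteq\{a,b,c\}$.
\end{enumerate}
Consider $\T$-valued random variables modulo constant factors. Let $X^a_{ab}$ be the set of those functions $\chi$ of $\zeta_{ab}$ that can be written as $\prod_{c\ne a,b}\chi_c$, with $\chi_c$ a $\T$-valued function of $\zeta_{ac}$. Put $t_{ab\to ac}\chi:=\chi_c$. Then:
\begin{enumerate}[\upshape(a)]
\item $X^a_{ab}=X^b_{ab}$, and this set is an orthonormal basis for the square-integrable functions of $\zeta_{ab}$;
\item $t_{ac\to bc}\circ t_{ab\to ac}=t_{ab\to bc}$.
\end{enumerate}
\end{lemma}

By (ii), the variables at a vertex become mutually independent when any one of them is omitted. So the $\chi_c$ are unique, and $t_{ab\to ac}$ is a bijection $X^a_{ab}\to X^a_{ac}$ that commutes with complex conjugation.

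\begin{proof}
Let $\nu_e$ be the law of $\zeta_e$. Fix distinct $a,b,c$, put $\theta_a:=(\zeta_{ad})_{d\ne a,b,c}$, and define $\theta_b,\theta_c$ similarly. By (ii), each of $\zeta_{ab},\zeta_{ac},\zeta_{bc}$ is independent of $\theta:=(\theta_a,\theta_b,\theta_c)$. So (i) gives random isomorphisms of measure spaces
\[
A(\theta_a):\nu_{ab}\to\nu_{ac},\qquad B(\theta_b):\nu_{ab}\to\nu_{bc},\qquad C(\theta_c):\nu_{ac}\to\nu_{bc},
\]
with $\zeta_{ac}=A\zeta_{ab}$ and $\zeta_{bc}=B\zeta_{ab}=C\zeta_{ac}$. Hence $B=CA$ a.s. Let $\alpha,\beta,\gamma$ be the laws of $A,B,C$, and let a check denote the image of a law under inversion.

\smallskip\noindent\emph{A compact group.}
The coordinates of $\theta$ become mutually independent when any one of them, say $\zeta_{ad}$, is omitted. Indeed, by (ii) we can split off the edges $bd$ and $cd$, using the triangles $abd$ and $acd$. For each further vertex $d'$, we then split off $ad'$ using $add'$, followed by $bd'$ and $cd'$ using $abd'$ and $acd'$. In particular, $A,B,C$ are pairwise independent.

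Let $\theta_a^-$ be $\theta_a$ with $\zeta_{ad}$ omitted. Given $(C,\theta_a^-)$, the map $A=C^{-1}B$ has law $C^{-1}\beta$. This law does not depend on $C$, since $C$ is independent of $\theta_a$. Therefore
\begin{equation}\label{eq:condA}
A\text{ has law }\alpha\text{ conditionally on }\theta_a^- .
\end{equation}
Similarly, $C^{-1}=AB^{-1}$ gives $\check\gamma=A\check\beta$ for a.e.\ $A$. As $\alpha=\check\gamma*\beta$, it follows that
\[
A^{-1}\alpha=\check\beta*\beta=:m\quad\text{for a.e. }A,\qquad\text{and so}\quad m=\check\alpha*\alpha.
\]
Thus $gm=m$ for $m$-a.e.\ $g$ in the Polish group $\operatorname{Aut}(\nu_{ab})$. The stabilizer $K_c$ of $m$ is a closed subgroup carrying the invariant probability measure $m$. It is therefore compact, with Haar measure $m$. Note that $K_c$ can be computed from either $A$ or $B$.

\smallskip\noindent\emph{The group is abelian.}
Condition on a typical value of $\theta_a^-$. Then $\zeta_{ab},\zeta_{ac},\zeta_{ad}$ keep their laws, are pairwise independent, and any two determine the third. By \eqref{eq:condA}, we can write $A=A_0g$, where $A_0$ is fixed and $g=g(\zeta_{ad})$ is Haar distributed in $K_c$.

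Since $g\zeta_{ab}$ is independent of $\zeta_{ab}$, the compact group $K_c$ acts ergodically. So we may identify the space of $\zeta_{ab}$ with a homogeneous space $K_c/L$. The pair $(\zeta_{ab},g\zeta_{ab})$ determines $g$, which forces $L$ to be trivial. Thus $x:=\zeta_{ab}\in K_c$, and $K_c$ acts by left translations.

Next, $\zeta_{ad}$ is a function of $(g,x)$, while $(\zeta_{ad},g)$ is independent of $x$. So $\zeta_{ad}$ is a function of $g$, and we may identify the two. Given $\zeta_{ac}$, the resulting isomorphism $\nu_{ab}\to\nu_{ad}$ is $x\mapsto hx^{-1}$, where $h:=A_0^{-1}\zeta_{ac}$ is Haar distributed. By \eqref{eq:condA} for the triangle $abd$, the group $K_d$ consists of the right translations. In other words, $K_d$ is the centralizer of $K_c$ in $\operatorname{Aut}(\nu_{ab})$.

This holds for all distinct $c,d\notin\{a,b\}$, and there are at least three such vertices. Hence all the groups $K_c$ coincide with a single abelian group $K$, which acts simply transitively. Its $\T$-valued eigenfunctions, modulo constants, form an orthonormal basis $X$.

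\smallskip\noindent\emph{Identifying the eigenfunctions.}
If $\chi\in X$, then $\chi\circ A^{-1}$ is a.s.\ proportional to a fixed function $\chi_c$. Thus $\chi(\zeta_{ab})\overline{\chi_c(\zeta_{ac})}$ is a function of $\theta_a$. Doing this for every $c$, we see that $\chi\prod_c\overline{\chi_c}$, as a function of the independent variables $(\zeta_{ac})_{c\ne a,b}$, depends on none of them. So $\chi\in X^a_{ab}$.

Conversely, if $\chi=\prod_c\chi_c$, then $\chi\circ A^{-1}$ is a.s.\ proportional to $\chi_c$, so $\chi$ is an eigenfunction of $K$. Hence $X^a_{ab}=X$, and symmetrically $X^b_{ab}=X$. Finally, $t_{ab\to ac}\chi=\chi\circ A^{-1}$ a.s., so (b) follows from $B=CA$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $W:=[0,k+1]$, so that $S$ is a face of $W$.

\smallskip\noindent\emph{Step 1: orthogonality.}
It suffices to show that a cocycle $c$ with $\E(c\mid\IC_{<S})\ne0$ is a coboundary. Put $m:=|\E(c\mid\IC_{<S})|\le1$ and $\mathcal J:=\bigvee_{|T|\le k}\IC_T$ on $G^W$. By Lemma \ref{lem:free}, any $k+1$ of the variables $c(y_{W-i})$ are conditionally independent over $\mathcal J$, and $|\E(c(y_{W-i})\mid\mathcal J)|=m(y_{W-i})$. So $\delta c=1$ gives
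\[
m(y_{W-i})=\prod_{j\ne i}m(y_{W-j})\qquad(i\in W).
\]
Hence all the $m(y_{W-i})$ are equal a.e., so $m$ is a constant with $m=m^{k+1}$. As $m\ne0$, we get $m=1$; that is, $c$ is $\IC_{<S}$-measurable. Applying Lemma \ref{lem:freeze} to the factors of $\delta c=1$ and fixing a typical $\sigma$, we see that $c$ is an invariant product. By Lemma \ref{lem:partite}(b), it is a coboundary.

\smallskip\noindent\emph{Step 2: conditioning.}
Let $f\in L^2(\ZC_S)$ be orthogonal to all the summands; we must show that $f=0$. Choose an invariant $\ZC_S$-measurable $\zeta:G^{k+1}\to[0,1]$ such that $f$ is a function of $\zeta$, and such that on $k+2$ points the value of $\zeta$ on each face is a.s.\ a Borel function of its values on the other faces. This is possible by iterating Lemma \ref{lem:fill} countably many times.

Let $V:=Z\sqcup W$, where $|Z|=k+1$ and $Z$ precedes $W$. Below, $R$ and $R'$ denote subsets of $V$ of size $k+1$, and $\zeta_R:=\zeta(y_R)$. Apply Lemma \ref{lem:coord} to the functions $\E(\zeta^n\mid\IC_{<S})$, $n\ge1$. Let $P_\eta$ be the conditional law of $(\zeta_R)_R$ given $\eta$. By Lemma \ref{lem:free}, the following hold for a.e.\ $\eta$:
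\begin{itemize}
\item the $P_\eta$-law of $\zeta_R$ depends only on $\eta|_R$;
\item for each face $T$ of $R$, the variable $\zeta_R$ is $P_\eta$-independent of $(\zeta_{R'})_{R'\not\supseteq T}$.
\end{itemize}
If $|U|=k+2$, then any $k+1$ faces of $U$ are independent and determine the last through a fixed Borel function. So the joint $P_\eta$-law of the faces of $U$ depends only on $\eta|_U$. If $|N|=k+3$, then the variables $\zeta_{N\setminus\{a,b\}}$, for distinct $a,b\in N$, satisfy the hypotheses of Lemma \ref{lem:K5} under $P_\eta$.

\smallskip\noindent\emph{Step 3: transporting characters.}
Fix such an $\eta$, and work with $\T$-valued random variables modulo constants. Let $X_R$ be the set of functions of $\zeta_R$ that factor over the other faces of $R+u$, where $u\notin R$. By Lemma \ref{lem:K5}(a), $X_R$ does not depend on $u$ and is an orthonormal basis.

If $R$ is a face of $U=\{u_0<\dots<u_{k+1}\}$, then each $\chi\in X_R$ extends uniquely to a family on the faces of $U$ with
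\begin{equation}\label{eq:alt}
\prod_i\chi_{U-u_i}^{(-1)^i}=1,\qquad\chi_{U-u_i}\in X_{U-u_i}.
\end{equation}
This defines bijections $\tau_{R\to R'}:X_R\to X_{R'}$ for \emph{adjacent} $R,R'$, meaning that $|R\cup R'|=k+2$.

We claim that these bijections compose consistently on any three pairwise adjacent sets. If the three are faces of one $U$, this follows from uniqueness in \eqref{eq:alt}. Otherwise they are $T+a$, $T+b$, $T+c$. Then $\tau_{T+a\to T+b}$ is the map $t$ of Lemma \ref{lem:K5} raised to the power $\epsilon(a)\epsilon(b)$, where $\epsilon(a):=(-1)^{|\{s\in T:\,s<a\}|}$. So the claim follows from Lemma \ref{lem:K5}(b).

Consequently, each $\chi\in X_Z$ extends uniquely to a family $(\chi_R)_{R\subseteq V}$ with $\tau_{R\to R'}\chi_R=\chi_{R'}$ for all adjacent pairs. To construct it, add the vertices $w\in W$ one at a time, and put $\chi_{T+w}:=\tau_{T+x\to T+w}\chi_{T+x}$ for an old vertex $x\notin T$. By the claim, this does not depend on $x$. Two adjacent new sets $T+w$ and $T'+w$ are both adjacent to the old set $T\cup T'$, so the claim also gives consistency between them.

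Thus $\chi\mapsto\chi_R$ is a bijection $X_Z\to X_R$. It can be computed along any path of adjacent sets inside $Z\cup R$.

\smallskip\noindent\emph{Step 4: producing a cocycle.}
The coordinates $\eta_T$ are independent. Fix a typical value of those with $T\cap Z\ne\emptyset$, so that Steps 2 and 3 apply for a.e.\ $\eta|_W$. The set $X_Z$ is determined by the law of the faces of $Z+w$, for any $w\in W$. This law involves only the fixed coordinates, because there are no coordinates indexed by singletons. So $X_Z$ is now a fixed countable set. Fix $\chi\in X_Z$ and $z\in Z$.

For each $T\subseteq W$ of size $k$, choose a representative $\phi_T$ of $\chi_{T+z}$ that is a Borel function of $(\eta|_T,\zeta_{T+z})$. To do so, follow a fixed path from $Z$ to $T+z$ inside $Z\cup T$. At each step, express the old face as a Borel function of the other $k+1$ faces, substitute this into the current representative, and give typical values to the $k$ unwanted faces; then conjugate if \eqref{eq:alt} requires it. These values can be chosen in a Borel way: take the quantiles of their laws at a point of $[0,1]^k$. By Fubini, a.e.\ such point works for a.e.\ $\eta|_W$.

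For $R=\{r_0<\dots<r_k\}\subseteq W$, put
\[
F_R:=\prod_j\phi_{R-r_j}^{(-1)^j}.
\]
By \eqref{eq:alt} on $R+z$, the variable $F_R$ represents $\chi_R$. It therefore equals its $P_\eta$-conditional expectation given $\zeta_R$. This is a Borel function of $(\eta|_R,\zeta_R)$, which we again denote by $F_R$. Moreover,
\begin{equation}\label{eq:Fcocycle}
\prod_{i\in W}F_{W-i}^{(-1)^i}=1\quad P_\eta\text{-a.s.},
\end{equation}
because each $\phi_T$ occurs twice, with opposite exponents.

The $P_\eta$-law of the faces of $W$ depends only on $\eta|_W$, and not on the coordinates we fixed. So \eqref{eq:Fcocycle} holds for a.e.\ $(y_W,\rho)$ on the original space. For fixed $\rho$, each $F_R$ is an invariant function of $y_R$. By Lemma \ref{lem:partite}(a), for a.e.\ $\rho$ the function $F_S$ is a cocycle times an invariant product.

For fixed $\rho$, the variables $\eta|_S$ are $\IC_{<S}$-measurable. Our assumption on $f$ thus gives $\int f\,\overline{F_S}\,u(\eta|_S)\,dy=0$ for every bounded Borel $u$. Integrating over $\rho$, we find that $f$ is $P_\eta$-orthogonal to $\chi_S$ for a.e.\ $\eta|_S$. As $\chi$ ranges over the countable set $X_Z$, the $\chi_S$ range over the basis $X_S$. Hence $f=0$.
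\end{proof}

\section{A version for finite and compact groups}

We now return to individual groups, where mixing can only be approximate.

\medskip\noindent\textit{Credits.} The passage through ultraproducts is that of \cite{BT,Ts}. It requires the stability of cocycles, for which we use the dimension-shifting argument of Austin and Moore \cite{AM}. We include this argument in the form we need.

\subsection{Approximate mixing and inverse theorems}

\begin{defn}
A compact group $G$ is \emph{$\e$-mixing of order $k$} if $\cut f\le\inv f+\e$ for every invariant $f$ on $G^2,\dots,G^{k+1}$ with $|f|\le1$.
\end{defn}

\begin{theorem}\label{thm:compact}
Let $k\ge2$, and let $G$ range over compact groups.
\begin{enumerate}[\upshape(a)]
\item For every $\e>0$ there is $D$ such that, if $G$ is $D$-quasirandom and $H^j(G)=0$ for $2\le j\le k$, then $G$ is $\e$-mixing of order $k$.
\item For every $D$ there is $\e>0$ such that, if $G$ is $\e$-mixing of order $k$, then $G$ is $D$-quasirandom and $H^j(G)=0$ for $2\le j\le k$.
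\item For every $\e>0$ there is $D$ with the following property. If $G$ is $D$-quasirandom and $H^j(G)=0$ for $2\le j<k$, then for every invariant $f$ on $G^{k+1}$ with $|f|\le1$ there is a $k$-cocycle $c$ such that
\[
\bx f^{2^{k+2}}-\e\le\inv{f\bar c}\le\bx f .
\]
\end{enumerate}
\end{theorem}

For $k=2$, part (c) has no cohomological hypothesis. So in every sufficiently quasirandom group, each $f:G^2\to\mathbb C$ bounded by $1$ admits a $2$-cocycle $c$ and functions $u,v,w$ bounded by $1$ with
\[
\Big|\int f(g,h)\,\overline{c(g,h)}\,u(g)v(h)w(gh)\,dg\,dh\Big|\ge\bx f^{16}-\e .
\]
For finite groups, the hypothesis can be removed in every degree by passing to a cover. Recall that a \emph{Frattini cover} of $G$ is an epimorphism onto $G$ whose kernel lies in the Frattini subgroup.

\begin{theorem}\label{thm:cover}
For all $k\ge1$ and $\e>0$ there is $D$ such that every $D$-quasirandom finite group $G$ has a finite Frattini cover $\pi:\tilde G\to G$ with the following property. For every invariant $f$ on $G^{k+1}$ with $|f|\le1$, we have $\inv{f\circ\pi}\ge\cut f-\e$. In particular,
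\[
\bx f^{2^{k+1}}-\e\le\inv{f\circ\pi}\le\bx f .
\]
\end{theorem}

\begin{remark}
The inverse problem for box norms along dependent directions was studied by Austin \cite{Au}, who described the extremal and nearly extremal functions on compact abelian groups. Ziegler \cite{Z1,Z2} proves an inverse theorem for three dependent directions over $\mathbb F_p^n$, which she credits first to the language model Astra, and reports a version for cyclic groups. Over $\mathbb F_p^n$, the obstructions are the functions $u(g)v(h)w(g+h)e(B(g,h))$ with $B$ bilinear. The case $k=2$ of Theorem \ref{thm:compact}(c) is the analogue for quasirandom groups. For $k+1$ directions in general position over $\mathbb F_p^n$, Ziegler obtains an abelian extension, but not an inverse theorem \cite[Section 1.3]{Z2}. We know of no earlier inverse theorem of this kind for quasirandom groups.
\end{remark}

\begin{examples}
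Say that a sequence of groups mixes to order $k$ if it is $\e$-mixing of order $k$ with $\e\to0$.
\begin{enumerate}[(a),leftmargin=*]
\item The groups $A_n$, and $\mathrm{PSL}_2(q)$ with $q$ odd, mix to order $1$ but not $2$, because their Schur multipliers are nontrivial.
\item The groups $\mathrm{SL}_n(q)$, $n\ge2$, mix to order $2$ as their orders tend to infinity, because only finitely many have a nontrivial Schur multiplier. So in these groups, if $A\subseteq G^2$ satisfies $\inv{1_A-p}=o(1)$, then $(p^4+o(1))|G|^3$ triples $(g,h,l)$ have $(g,h),(gh,l),(g,hl),(h,l)\in A$. In Example \ref{ex:spin}, the set $\{c=1\}$ satisfies this hypothesis with $p=1/2$, but the proportion of such triples tends to $1/8$.
\item The groups $\mathrm{SL}_2(q)$ with $q$ odd do not mix to order $3$. Their Sylow $2$-subgroups are generalized quaternion, so $H^3(G)\cong H^4(G,\Z)\ne0$ \cite[Chapter VI]{Br}.
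\item For compact Lie groups, $H^j(G)\cong H^{j+1}(BG,\Z)$ for $j\ge1$ \cite{AM}. Hence $\mathrm{SU}(n)$ mixes to order $2$ as $n\to\infty$, but not to order $3$: the obstruction is the second Chern class.
\item The universal Frattini covers of increasingly quasirandom finite groups mix to every order, as the proof of Theorem \ref{thm:cover} shows.
\end{enumerate}
\end{examples}

\subsection{Stability of cocycles}

In this subsection we write $\T$ as $\R/\Z$, and $\|c\|_1$ denotes the mean distance of $c$ from $0$.

\begin{lemma}\label{lem:stable}
For each $k\ge1$ there is $C_k$ such that, on any compact group, every $k$-cocycle $c$ with $\|c\|_1\le1/C_k$ equals $\delta b$ for a cochain $b$ with $\|b\|_1\le C_k\|c\|_1$.
\end{lemma}
\begin{proof}
Let $M$ be a Polish abelian group with a bounded invariant metric, on which $G$ acts continuously by isometric automorphisms. We claim that each equivariant measurable cocycle $c:G^{k+1}\to M$ can be written as $\delta b+e$, with $b,e$ equivariant and
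\[
\|b\|_1+\|e\|_\infty=O_k(\|c\|_1).
\]
For $k=0$, a cocycle is constant, so we take $e=c$.

For $k\ge1$, let $M'$ be the space of measurable maps $\phi:G\to M$, with the $L^1$ metric and the action $(g\phi)(z):=g\phi(g^{-1}z)$. It contains $M$ as the constants. The $M'$-valued cochain $a(y_1,\dots,y_k):=c(\,\cdot\,,y_1,\dots,y_k)$ satisfies $\delta a=c$ and $\|a\|_1=\|c\|_1$. Its image in $M'/M$ is therefore a cocycle, which by induction is $\delta\bar b+\bar e$.

Lift $\bar b,\bar e$ to equivariant $M'$-valued cochains $b',e'$, at most doubling the norms. For this, use a Borel section when the first variable is $1$, and extend by equivariance. Then $b:=a-\delta b'-e'$ takes values in $M$, and $c=\delta b+\delta e'$. This proves the claim.

Now take $M=\R/\Z$. If $\|c\|_1$ is small enough, then $\|e\|_\infty<1/(k+2)$, so $e$ lifts to a real cocycle with the same bound. A bounded real cocycle is the coboundary of its average over the first variable, which finishes the proof.
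\end{proof}

\subsection{Proofs of Theorems \ref{thm:compact} and \ref{thm:cover}}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
Let $G$ be the ultraproduct of compact groups $G_n$ over a nonprincipal ultrafilter $\alpha$. Every bounded measurable function on $G^m$ agrees a.e.\ with an ultralimit of measurable functions with the same bound. Working in the variables $g_i$, the same is true of invariant functions and of cochains. So each of our three norms commutes with ultralimits. We record three consequences.

First, by Proposition \ref{prop:norms}, $G$ is mixing of order $k$ if and only if, for each $\e>0$, $\alpha$-a.e.\ $G_n$ is $\e$-mixing of order $k$.

Second, $G$ is mixing if and only if, for each $D$, $\alpha$-a.e.\ $G_n$ is $D$-quasirandom. One direction is \eqref{eq:gowers}. For the other, let $\psi$ be the character of a nontrivial irreducible representation of dimension $d$. Then $f:=\psi(y_0^{-1}y_1)/d$ has $\inv f=0$, while testing against a diagonal matrix coefficient gives $\cut f\ge d^{-3}$.

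Third, every cocycle of $G$ is an ultralimit of cocycles, and $H^j(G)$ is the ultraproduct of the groups $H^j(G_n)$. Indeed, if a cocycle is the ultralimit of cochains $c_n$, then $\|\delta c_n\|_1\to0$ along $\alpha$. Lemma \ref{lem:stable}, applied to $\delta c_n$, corrects the $c_n$ to cocycles without changing the ultralimit. If the ultralimit of cocycles $c_n$ is a coboundary, then the $c_n$ are close to coboundaries. By the same lemma, $\alpha$-a.e.\ $c_n$ is then a coboundary.

If (a) or (b) failed, an ultraproduct of counterexamples would contradict Corollary \ref{cor:criterion}. If the lower bound in (c) failed, an ultraproduct of counterexamples would be mixing of order $k-1$ and would contradict Corollary \ref{cor:inverse}. The upper bound in (c) holds because $\bx{f\bar c}=\bx f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
We may assume that $k\ge2$, by \eqref{eq:gowers}. Every finite group $G$ has a \emph{universal Frattini cover} $\hat G\to G$. This is a Frattini cover by a finitely generated projective profinite group \cite[Chapter 22]{FJ}. Being projective, $\hat G$ has cohomological dimension at most $1$, so its continuous cohomology with coefficients in $\Q/\Z$ vanishes in degrees $j\ge2$.

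We first check that $H^j(\hat G)=0$ for $j\ge2$. A measurable cocycle $c$ is close in mean to a cochain on a finite quotient $Q$. By Lemma \ref{lem:stable} on $Q$, we may take this cochain to be a cocycle. By the same lemma on $\hat G$, it is cohomologous to $c$. Since $H^j(Q,\R/\Q)=0$, we may take it to be $\Q/\Z$-valued, and then it is a coboundary on $\hat G$.

Next, suppose that $G$ is $D$-quasirandom, $D\ge2$, and that $\hat G$ has a nontrivial representation of dimension $d$. Its image is finite and has a simple quotient $\Sigma$. The Frattini subgroup of $\hat G$ maps trivially to $\Sigma$, so $\Sigma$ is a quotient of $G$, and in particular is nonabelian. By Jordan's theorem, $|\Sigma|$ is bounded in terms of $d$. Since $D\le|\Sigma|$, the group $\hat G$ is arbitrarily quasirandom once $D$ is large.

By Theorem \ref{thm:compact}(a), $\hat G$ is then $\e/2$-mixing of order $k$. Lifting $f$ to $\hat G$ does not decrease its cut norm. So the lift has correlation at least $\cut f-2\e/3$ with a product of invariant test functions. These can be approximated in mean by invariant test functions on a finite quotient $\tilde G$ of $\hat G$ that maps onto $G$. The set of functions $f$ on the finite set $G^{k+1}$ with $|f|\le1$ is compact, so one $\tilde G$ serves for all of them. The displayed bounds follow from \eqref{eq:norms} and $\bx{f\circ\pi}=\bx f$.
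\end{proof}

\begin{remark}
The correlation bounds above are polynomial in $\bx f$. The threshold $D$, however, comes from a compactness argument, and we obtain no explicit bound for it or for the degree of the cover. The inverse theorems do not apply to groups that have nontrivial representations of small dimension.
\end{remark}

\end{document}
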